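# Convergence of the total reflection ideal and approximation of formal CR maps

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

A formal equivalence between real-analytic submanifolds of $\mathbb C^n$ cannot always be replaced by a holomorphic one, as the surfaces of Moser and Webster [16] show. For minimal generic submanifolds, Merker [11] proved that the reflection function of a formal equivalence converges, and deduced that the equivalence can be approximated to every order by holomorphic ones. Meylan, Mir and Zaitsev [13] obtained approximation for arbitrary formal maps when the target is real-*algebraic*. The same statement for real-*analytic* targets is Conjecture 2.4 in Rothschild's survey [20]. We prove here a convergence theorem with no hypothesis on the map or on the target, and the conjecture follows from it. We also show that a map which is a solution to a sufficiently high finite order already yields a holomorphic solution. Finally, we examine how far minimality can be relaxed. In particular, we determine exactly which real-analytic hypersurfaces have the approximation property for all targets.

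## §2. The total reflection ideal and formal CR maps

### 2.1. The total reflection ideal

Let $(M,0)\subset\mathbb C^n$ be a generic real-analytic submanifold of CR dimension $m$. In suitable coordinates $t=(w,z)$, $\tau=(\zeta,\xi)\in\mathbb C^m\times\mathbb C^{n-m}$, its complexification $\mathcal M$ is given by $\xi=\Theta(\zeta,t)$, or equivalently by $z=\bar\Theta(w,\tau)$. Both $(t,\zeta)$ and $(\tau,w)$ are coordinates on $\mathcal M$.

All formal maps vanish at the origin. "Close" means "agreeing to high order". Let $(M',0)\subset\mathbb C^{n'}$ be a real-analytic set, and let $\rho'$ be a finite system of generators of its ideal. A formal map $h(t)$ *sends $M$ into $M'$* if $\rho'(h(t),\bar h(\tau))=0$ on $\mathcal M$.

For any formal map $h\in\mathbb C[[t]]^a$, call a *relation* of $h$ any series

$$\rho(t,\tau,x,G(\tau))\big|_{\mathcal M}\in\mathbb C[[t,\zeta,x]],\qquad x\in\mathbb C^a,\tag{2.2}$$

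which vanishes for $x=h(t)$. Here $\rho$ is convergent, and $G$ is an arbitrary formal map with any number of components. The *total reflection ideal* $\mathcal J(h)\subset\mathbb C[[t,x]]$ is generated by the coefficients of the monomials $\zeta^\beta$ in all relations. It contains the ideal of the analytic closure of the graph,

$$I(h)=\{\psi\in\mathbb C\{t,x\}:\ \psi(t,h(t))=0\}.$$

**Theorem 2.3.** *If $(M,0)$ is minimal, the total reflection ideal of every formal map $h$ is convergent:* $\mathcal J(h)=I(h)\,\mathbb C[[t,x]]$.

*Remarks.* **(a)** Thus every formal zero $H(t)$ of $I(h)$ satisfies all relations of $h$. By Artin's theorem [1], there are convergent such $H$ arbitrarily close to $h$.

**(b)** This contains the main theorem of [11]. Let $h=(h^1,h^2)$ send $M$ into a generic submanifold $\xi'=\Theta'(\zeta',t')$, and take $H$ convergent as in (a). Then

$$\Theta'(\bar h^1(\tau),H(t))=\bar h^2(\tau)=\Theta'(\bar h^1(\tau),h(t))\quad\text{on }\mathcal M.$$

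If $h$ is an equivalence, $(t,\bar h^1(\tau))$ are formal coordinates on $\mathcal M$. Hence $\Theta'(\zeta',h(t))=\Theta'(\zeta',H(t))$ converges.

**(c)** The approximation statements below extend to nongeneric CR submanifolds. Such a submanifold is generic in a complex submanifold. One approximates there and truncates the remaining terms of $h$.

*Applications.*

• The first is the conjecture, together with a parametrized form of it.

**Corollary 2.4.** *Let $(M,0)$ be minimal, let $(M',0)\subset\mathbb C^{n'}$ be any real-analytic set, and let $h$ be any formal map sending $M$ into $M'$.*

1. *There are holomorphic germs sending $M$ into $M'$ arbitrarily close to $h$.*
2. *There are a holomorphic germ $\Phi:(\mathbb C^n\times\mathbb C^q,0)\to(\mathbb C^{n'},0)$ sending $M\times\mathbb C^q$ into $M'$, and a formal map $u(t)$, such that $h(t)=\Phi(t,u(t))$.*

This gives a necessary and sufficient condition for convergence.

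**Corollary 2.5.** *Let $(M,0)$ be minimal. A divergent formal map sending $M$ into $M'$ exists if and only if some holomorphic germ $\Phi(t,u)$, with $u\in\mathbb C$ and $\partial_u\Phi\not\equiv0$, sends $(M\times\mathbb C,0)$ into $(M',0)$.*

• The second is a strong approximation theorem, obtained by running the proof over a larger field.

**Theorem 2.6.** *Let $(M,0)$ be minimal and $(M',0)$ a real-analytic set. For every $\ell$ there is an $N$ with the following property. If $h$ is a formal map and $\rho'(h,\bar h)|_{\mathcal M}$ has order at least $N$, then some holomorphic germ $H$ sending $M$ into $M'$ satisfies $H\equiv h \bmod (t)^\ell$.*

### 2.7. Nonminimal sources

Say that $(M,0)$ has the *approximation property* if Corollary 2.4(1) holds for all $M'$ and all $h$. Let $c$ be the codimension in $M$ of the local CR orbit of $0$, so that minimality means $c=0$.

If $c=1$, the orbit is cut out by a smooth complex hypersurface $V$. An *equation* of $V$ is a holomorphic germ $g$ vanishing on $V$ with $dg(0)\ne0$. We call $(M,0)$

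- *flat* if some equation satisfies $g(t)=\bar g(\tau)$ on $\mathcal M$;
- *1-nonminimal* if no equation satisfies $g(t)-\bar g(\tau)\in(g^2)$ on $\mathcal M$.

**Theorem 2.8.**

1. *If $c=1$, then $(M,0)$ has the approximation property if and only if it is flat or 1-nonminimal.*
2. *If all CR orbits near $0$ have the same codimension $c$, the property holds if and only if $c\le1$ or $m=0$.*

*In particular, a real-analytic hypersurface germ has the approximation property if and only if it is minimal, 1-nonminimal or Levi-flat. In each case of failure, the target can be taken to be a submanifold.*

For hypersurfaces these are the usual notions. Flat means Levi-flat. Any other nonminimal hypersurface reads $\operatorname{Im}z=(\operatorname{Re}z)^k\varphi(w,\bar w,\operatorname{Re}z)$ in normal coordinates, with $\varphi(w,\bar w,0)\not\equiv0$. If $k\ge2$, then $z-\xi\in(z^2)$. If $k=1$, the restriction of $z/\xi$ to $\{z=\xi=0\}$ is nonconstant and equals $1$ for $\zeta=0$. An equation $g=\alpha z$ with $g/\bar g=1$ on this set would force $\alpha(w,0)$, and then $z/\xi$, to be constant there. So 1-nonminimal means $k=1$.

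Part 2, applied to $M=\mathbb C\times\mathbb R^2$, shows that Conjecture 2.2 of [20], on approximation at generic points of any real-analytic submanifold, is false. We do not classify the germs with $c\geq2$ whose nearby orbits have varying dimension.

*Comparison with earlier results.* For analytic generic targets, Corollary 2.4(1) was known under rank or transversality conditions on $h$ [11, 3, 12, 21]. For arbitrary $h$, it was known when $M=\mathbb C^n$ [14] and when $M'$ is algebraic [13]. Mir [15] treated partially algebraic systems when the orbits have constant codimension at most one. Theorem 2.6 for $M=\mathbb C^n$ is due to Hickel and Rond [7].

For arbitrary analytic targets, Lamel and Mir [10] proved that a divergent map from a minimal generic source goes into the set of points of infinite D'Angelo type. Corollary 2.4(2) strengthens this by producing a convergent family through the map itself.

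In the nonminimal case, Juhlin and Lamel [8] proved convergence results for equivalences of 1-nonminimal hypersurfaces. Kossovskiy and Shafikov [9] constructed particular hypersurfaces which are formally but not holomorphically equivalent.

*Remark on the method.* From Merker [11] we take the idea of applying Artin's theorem along Segre chains and transferring the solution between two conjugate systems. The relations (2.2), their rank, and the derivations of Lemma 5.1 come from Lamel and Mir [10]. The analytic closure of the graph, and the control of a finite loss of order along chains, appear in [13]. Closed Segre chains are due to Baouendi, Ebenfelt and Rothschild (see [2]). Weierstrass systems and ultraproducts are used as in [4, 7, 15]. The new steps are the two-sided identity of Lemma 5.2 and the induction of §6, which treats all formal maps simultaneously.

## §3. Notation and preliminaries

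### 3.1. Segre chains

On $\mathcal M$, let $\mathcal L_{w'}$ translate $w$ by $w'$ and fix $\tau$. Let $\underline{\mathcal L}_{\zeta'}$ translate $\zeta$ by $\zeta'$ and fix $t$. Write $\Lambda_s$ for an alternating composition of these flows, with parameters $s=(s_1,\dots,s_j)\in\mathbb C^{mj}$.

We use the Segre set theorem ([2, Chapter X]; for the language of flows see [11, §4]). *The complexification $\mathcal O\subset\mathcal M$ of the CR orbit of $0$ is a submanifold of codimension $c$, preserved by both flows. For $j$ large, $s\mapsto\Lambda_s(0)$ has generic rank $\dim\mathcal O$.* Fix such a $j$.

By invariance, $\mathcal O=\{t\in V\}=\{\tau\in\bar V\}$ for a complex submanifold $V$ of codimension $c$.

### 3.2. Three classes of series

Let $K\supset\mathbb C$ be a field. We use three families of rings of power series.

- $W_1$: the convergent series, with $K=\mathbb C$.
- $W_2$: here $K=\mathbb C$ and there is a distinguished scalar variable $\varepsilon$. The series are the $\Phi(u,b(\varepsilon))$, where $\Phi$ is convergent and $b$ is any finite tuple in $\varepsilon\mathbb C[[\varepsilon]]$.
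- $W_3$: the series with coefficients in some finitely generated $\mathbb C$-algebra $B\subset K$ which become convergent under every $\mathbb C$-algebra homomorphism $B\to\mathbb C$.

Each class is stable under differentiation and substitution in the variables other than $\varepsilon$.

**Theorem 3.3** (Artin [1]; Denef–Lipshitz [4, Theorem 1.1]). *Let $W$ be one of these classes. Every formal solution $x(u)$, vanishing at the origin, of a finite system $R(u,x)=0$ with $R\in W$ has solutions in $W$ arbitrarily close to it.*

The theorem of Denef and Lipshitz holds for every Weierstrass system over a field of characteristic zero or over $\mathbb C[[\varepsilon]]$; see also [19, Definition 2.19]. Such a system contains the polynomials and is compatible with permuting, adding and omitting variables. It is closed under inversion of units, under Weierstrass division and, over $\mathbb C[[\varepsilon]]$, under division by $\varepsilon$.

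Only the divisions need checking. In $W_2$, perform Weierstrass division on the series $\Phi$ and then substitute $b$. To divide by $\varepsilon$, write $b=\varepsilon(b'(0)+\tilde b)$. In $W_3$, adjoin to $B$ the inverse of the leading coefficient of the divisor. Division then takes place over $B$ and commutes with all homomorphisms $B\to\mathbb C$.

**Lemma 3.4.** (a) *If $P\subset K[[u,u']]$ is stable under $\partial_{u'}$, then $P$ and the $u'$-coefficients of its elements generate the same ideal.*

(b) *If a square system $R\in W$ has a formal solution $x(u)$ with $\det\partial_xR(u,x(u))\ne0$, then $x\in W$.*

*Proof.* For (a), use $\varphi(u,0)=\sum_\beta(-u')^\beta\partial_{u'}^\beta\varphi/\beta!$ and the fact that ideals are closed in the adic topology.

For (b), any other solution $x^*$ satisfies $A\,(x^*-x)=0$, where the matrix $A$ is close to the Jacobian matrix when $x^*$ is close to $x$. So $x$ is isolated, and Theorem 3.3 applies. ∎

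### 3.5. Relations and specializations

Formal maps may now have coefficients in $K$. In (2.2) we allow $\rho$ to be a $K$-linear combination of convergent series.

The series of the form (2.2) make up a ring $\mathcal S$. It is stable under $\partial_x$ and under convergent vector fields on $\mathcal M$, since derivatives of $G$, less their constant terms, may be appended to $G$. The relations of $F(t)$ form an ideal $\mathcal P(F)\subset\mathcal S$ stable under $\partial_\zeta$. By Lemma 3.4(a), $\mathcal P(F)$ and $\mathcal J(F)$ generate the same ideal of $K[[t,\zeta,x]]$.

Exchanging $t$ and $\tau$ defines $\underline{\mathcal P}(G)$ and $\underline{\mathcal J}(G)\subset K[[\tau,y]]$ for a formal map $G(\tau)$. Every statement below has such a mirror version.

A formal map $F_1$ is a *specialization* of $F$ if it is a zero of $\mathcal J(F)$, that is, if $\mathcal P(F)\subset\mathcal P(F_1)$. This notion is transitive. It is preserved when both maps are inserted in a convergent map $\Phi(t,\cdot)$. If $F_1$ and $G_1$ are specializations of $F$ and $G$, then on $\mathcal M$

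$$\rho(t,\tau,F,G)=0\ \Longrightarrow\ \rho(t,\tau,F_1,G)=0\ \Longrightarrow\ \rho(t,\tau,F_1,G_1)=0.\tag{3.6}$$

Our task is therefore to find convergent specializations.

## §4. Approximation along Segre chains

Fix a class $W$. For $W_2$, the variable $\varepsilon$ is counted among the variables $s$ of the next definition.

**Definition 4.1.** A holomorphic germ $v(s)$ with values in $(\mathbb C^n,0)$ is *$t$-admissible* if, for every formal map $F(t)$ and every $\ell\ge1$, there is a tuple $X(s,\eta)\in W$, $\eta\in\mathbb C^n$, such that

$$X-F(v(s)+\eta)\in(v(s),\eta)^\ell,\qquad \psi(v(s)+\eta,X)\in(\eta)^\ell\quad\text{for all }\psi\in\mathcal J(F).\tag{4.2}$$

The ideals are taken in $K[[s,\eta]]$. The mirror notion is *$\tau$-admissibility*.

The induction step, proved in §§5–6, is the following.

**Proposition 4.3.** *Let $(v,v')$ be a holomorphic germ with values in $(\mathcal M,0)$. Then $v$ is $t$-admissible if and only if $v'$ is $\tau$-admissible.*

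We first draw its consequences.

**Lemma 4.4.** *Suppose that $c=0$ and $W=W_1$ or $W_3$, or that $c=1$ and $W=W_2$. Then there is a $t$-admissible germ $v(s,\sigma)$ such that $v(s,0)=0$ and $\partial_\sigma v(s,0)$ has generic rank $n$.*

*Proof.* If $c=0$, put $\gamma=0$ and $\sigma=s'$. If $c=1$, let $\gamma(\varepsilon)$ be a holomorphic curve in $\mathcal M$ transverse to $\mathcal O$ at $0$, and put $\sigma=(s',\varepsilon)$. In both cases the $t$-component $\gamma_t$, regarded as a function of $(s,\sigma)$, is admissible: take for $X$ a Taylor polynomial in $\eta$ of $F(\gamma_t+\eta)$.

Let $v$ be the $t$-component of

$$\Gamma(s,\sigma)=\Lambda_s^{-1}\circ\Lambda_{s+s'}(\gamma).$$

Each flow in this composition fixes $t$ or fixes $\tau$. By Proposition 4.3, admissibility of both components is preserved at each step. Clearly $\Gamma(s,0)=0$.

For generic $s$, the image of $\partial_{s'}\Gamma(s,0)$ is $T_0\mathcal O$. When $c=1$, the vector $\partial_\varepsilon\Gamma(s,0)=\gamma'(0)$ supplies the missing direction. So $\partial_\sigma\Gamma(s,0)$ maps onto $T_0\mathcal M$. ∎

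Choose an $n\times n$ minor $J(s)\not\equiv0$ of $\partial_\sigma v(s,0)$, and set the other $\sigma$-variables equal to zero. The inverse function theorem gives $\theta(s,t)$, with components in $(t)\,\mathbb C\{s\}[1/J][[t]]$, such that $v(s,\theta(s,t))=t$. It converges in $t$ for each small $s$ with $J(s)\ne0$.

Given $F$ and $\ell$, let $T$ be the Taylor polynomial of $F$ of degree less than $\ell$. Since $v\in(\sigma)$, putting $\eta=0$ in (4.2) gives $X_0(s,\sigma)\in W$ with

$$X_0-T(v)\in(\sigma)^\ell,\qquad\psi(v,X_0)=0\quad\text{for all }\psi\in\mathcal J(F).\tag{4.5}$$

**Proposition 4.6.** *Let $K=\mathbb C$, and let $F(t)$ be a formal map.*

(a) *If $c=0$, then $F$ has convergent specializations arbitrarily close to it.*

(b) *If $c=1$, then $F$ has arbitrarily close specializations of the form $\Phi(t,b(g(t)))$. Here $\Phi$ is convergent, $b$ is a formal map of one variable, and $g$ is an equation of $V$. In the flat case we may take $g=\bar g$ on $\mathcal M$.*

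*Proof.* Use $W_1$ for (a) and $W_2$ for (b). The series $v$ and $X_0$ lie in $(\sigma)$, and their $\sigma$-coefficients are holomorphic on a common polydisc $U$ in the variables $s$. Hence (4.5) consists of identities between holomorphic functions on $U$.

Evaluate them at a small $s^0\in U$ with $J(s^0)\neq0$, and substitute $\sigma=\theta(s^0,t)$. Then $X_0(s^0,\theta(s^0,t))$ is a specialization of $F$, congruent to $F$ modulo $(t)^\ell$. This proves (a).

In case (b) the map has the stated form, with $g$ the $\varepsilon$-component of $\theta(s^0,t)$. If $g_0$ is any equation of $V$, then $g_0\circ v$ is $\varepsilon$ times a function equal to $(g_0\circ\gamma_t)'(0)\ne0$ at $\sigma=0$. So $g_0/g$ is a unit, and $g$ is an equation of $V$.

If $g_0=\bar g_0$ on $\mathcal M$, both flows preserve $g_0$. Parametrizing $\gamma$ by $g_0$ then gives $g=g_0$. ∎

## §5. Derivations and conjugate reflection identities

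Nothing in §§5–6 uses minimality. Let $L=\operatorname{Frac}K[[t,\zeta]]$. For a formal map $F(t)$, let $r$ be the dimension over $L$ of the span of the gradients $\partial_x\varphi|_{x=F}$, $\varphi\in\mathcal P(F)$.

The ring $L[[x-F]]$ is the completion of the localization of $K[[t,\zeta,x]]$ at the prime $(x-F)$. By faithful flatness, if two ideals of $K[[t,\zeta,x]]$ satisfy $I_1\subset I_2\,L[[x-F]]$, then $\delta I_1\subset I_2$ for some $\delta$ with $\delta|_{x=F}\ne0$. We refer to this as *clearing denominators*.

**Lemma 5.1.** *The ideal $\mathcal J(F)\,L[[x-F]]$ is generated by any $r$ of its elements whose gradients at $F$ are independent.*

*Proof.* It suffices to treat one such family, since any other is obtained from it by an invertible matrix. Choose $\varphi_1,\dots,\varphi_r\in\mathcal P(F)$ and split $x=(x',x'')$ so that $\Delta=\det\partial\varphi/\partial x'$ is nonzero at $F$. For $j>r$ put

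$$D_j\varphi=\det\frac{\partial(\varphi_1,\dots,\varphi_r,\varphi)}{\partial(x',x_j)}.$$

This is a derivation of $\mathcal S$ which kills $\varphi_1,\dots,\varphi_r$. By the maximality of $r$, it preserves $\mathcal P(F)$.

On the quotient $L[[x-F]]/(\varphi_1,\dots,\varphi_r)=L[[x''-F'']]$ it induces $\Delta\,\partial_{x_j}$, and $\Delta$ is a unit there. The image of $\mathcal P(F)$ thus generates a proper ideal stable under all partial derivatives. In characteristic zero such an ideal is zero. ∎

**Lemma 5.2.** (a) *If $\rho(t,\tau,F,G)=0$ on $\mathcal M$, there is $\delta\in K[[t,\zeta,x,y]]$ such that $\delta(t,\zeta,F,G)\ne0$ and*

$$\delta\,\rho|_{\mathcal M}\in\big(\mathcal J(F),\underline{\mathcal J}(G)\big).$$

(b) *If $\rho_i(t,\tau,x,G)$, $1\le i\le r$, are relations of $F$ with independent gradients at $F$, there is $\delta$ such that $\delta(t,\zeta,F,G)\ne0$ and*

$$\delta\,\mathcal J(F)\subset\big(\rho_1,\dots,\rho_r,\underline{\mathcal J}(G)\big)\quad\text{in }K[[t,\zeta,x,y]].\tag{5.3}$$

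*Proof.* Take the generators in Lemma 5.1 from $\mathcal J(F)$, and solve them by the implicit function theorem over $\operatorname{Frac}K[[t]]$. We obtain $x=A(u)$, with $A(0)=F$, such that the kernel of this substitution is $\mathcal J(F)L[[x-F]]$. The essential point is that *the coefficients of $A$ depend only on $t$*. In the same way we obtain $y=A'(u')$ for $G$.

Since $\rho(t,\tau,x,G)\in\mathcal P(F)$, we have $\rho(t,\tau,A(u),G)=0$. The coefficient of $u^\alpha$ in $\rho(t,\tau,A(u),y)$ is a finite sum

$$\sum_{|\beta|\le|\alpha|}c_{\alpha\beta}(t)\,\partial_x^\beta\rho(t,\tau,F(t),y),\qquad c_{\alpha\beta}\in\operatorname{Frac}K[[t]],$$

and it vanishes at $y=G$. After multiplication by a common denominator it belongs to $\underline{\mathcal P}(G)$, because arbitrary formal series in $t$ are allowed in relations of $G$. It therefore vanishes at $y=A'(u')$.

Hence $\rho(t,\tau,A(u),A'(u'))=0$. This says that $\rho$ lies in the ideal $\mathcal I$ generated by $\mathcal J(F)$ and $\underline{\mathcal J}(G)$ in $L[[x-F,y-G]]$. Clearing denominators gives (a).

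Let $\chi_1,\dots,\chi_{r'}\in\underline{\mathcal J}(G)$ be generators as in Lemma 5.1. The ideal $\mathcal I$ is generated by $r+r'$ elements. It contains $\rho_1,\dots,\rho_r,\chi_1,\dots,\chi_{r'}$, whose Jacobian matrix at $(F,G)$ is block triangular of rank $r+r'$. These elements therefore generate $\mathcal I$. Clearing denominators gives (b). ∎

## §6. Passing to the next Segre chain

*Proof of Proposition 4.3.* By symmetry, we may assume that $v'$ is $\tau$-admissible. Fix $F$ and $\ell$. Choose $r$ relations of $F$ with independent gradients. By concatenation we may assume that they involve the same map $G$.

Take $\delta$ as in (5.3). Let $q$ be the order of the nonzero series $\delta(t,\zeta,F,G)\in K[[t,\zeta]]$, and put $\nu=\ell+q$. Admissibility of $v'$, applied to $G$ and $\nu$, gives a tuple $Y(s,\eta')\in W$.

Consider the point of $\mathcal M$ with coordinates

$$t=v(s)+\eta,\qquad\zeta=v'_\zeta(s)+\lambda,$$

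where $v'_\zeta$ is the $\zeta$-component of $v'$. At this point $\tau=v'(s)+e(s,\eta,\lambda)$, with $e$ convergent and $e\in(\eta,\lambda)$. Put $Y^*=Y(s,e)\in W$. Then

$$\chi(\tau,Y^*)\in(\eta,\lambda)^\nu\quad\text{for all }\chi\in\underline{\mathcal J}(G).\tag{6.1}$$

Each $\rho_i(t,\tau,F(t),y)$ is a relation of $G$, so it lies in the ideal generated by $\underline{\mathcal J}(G)$. By (6.1), the formal series $X=F(v+\eta)$ satisfies

$$\rho_i(t,\tau,X,Y^*)\in(\eta,\lambda)^\nu\quad(1\le i\le r),\qquad X-T(v+\eta)\in(v,\eta)^\nu,\tag{6.2}$$

where $T$ is the Taylor polynomial of $F$ of degree less than $\nu$.

Expand $\rho_i(t,\tau,x,Y^*)=\sum_\beta\lambda^\beta R_{i\beta}(s,\eta,x)$, with $R_{i\beta}\in W$. The first condition in (6.2) says that $R_{i\beta}(s,\eta,X)\in(\eta)^{\nu-|\beta|}$ for $|\beta|<\nu$. Treat the coefficients in all these ideal memberships, less their constant terms, as further unknowns. Then (6.2) is a finite system in $W$, with unknowns depending on $(s,\eta)$, which has a formal solution. By Theorem 3.3 it has a solution $X(s,\eta)\in W$. This $X$ satisfies the first half of (4.2).

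Now substitute $(x,y)=(X,Y^*)$ in (5.3). By (6.1) and (6.2),

$$\delta(t,\zeta,X,Y^*)\ \psi(v+\eta,X)\in(\eta,\lambda)^\nu\quad\text{for all }\psi\in\mathcal J(F).$$

For $s=0$ we have $(t,\zeta)=(\eta,\lambda)$ and $(X,Y^*)\equiv(F(t),G(\tau))$ modulo $(\eta,\lambda)^\nu$. Since $\nu>q$, the first factor does not belong to $(\eta,\lambda)^{q+1}$.

The order in $(\eta,\lambda)$ is additive on products, because $K[[s]]$ is a domain. So the second factor has order at least $\nu-q=\ell$. It does not depend on $\lambda$, so it lies in $(\eta)^\ell$. ∎

## §7. Formal maps and holomorphic maps

In this section $(M,0)$ is minimal.

*Proof of Theorem 2.3.* Choose relations $\rho_i(t,\tau,x,G)$, $1\le i\le r$, of $h$ with independent gradients. By the mirror version of Proposition 4.6(a), there is a convergent specialization $G_1$ of $G$ so close to $G$ that the gradients remain independent.

The series $\rho_i(t,\tau,x,G_1)|_{\mathcal M}$ converge and vanish at $x=h$. Their $\zeta$-coefficients therefore lie in $I(h)$, and $r$ of these coefficients have independent gradients. By Lemma 5.1 and clearing denominators,

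$$\delta\,\mathcal J(h)\subset I(h)\,\mathbb C[[t,\zeta,x]],\qquad\delta|_{x=h}\ne0.$$

The ideal $I(h)$ is prime, and prime ideals of convergent power series rings remain prime after completion [17, §§44–45]. So the ideal on the right is prime. It does not contain $\delta$, hence it contains $\mathcal J(h)$. Setting $\zeta=0$ finishes the proof. ∎

*Proof of Corollary 2.4.* Let $H$ be a convergent specialization of $h$ close to $h$. Then $\bar H$ is a specialization of $\bar h$, and (3.6) gives $\rho'(H,\bar H)=0$ on $\mathcal M$. This is (1).

Płoski's theorem [18] states that a formal solution of a convergent system has the form $\Phi(t,u(t))$, where $u(t)$ is a formal map and $\Phi(t,u)$ is a convergent solution of the system with $\Phi(0)=0$. Apply it to generators of $I(h)$.

By Theorem 2.3, for all $\alpha,\beta\in\mathbb C^q$ the maps $\Phi(t,t_1\alpha)$ and $\bar\Phi(\tau,\tau_1\beta)$ are specializations of $h$ and $\bar h$. Write

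$$\rho'(\Phi(t,u),\bar\Phi(\tau,u'))|_{\mathcal M}=\sum R_{\mu\nu}\,u^\mu u'^\nu.$$

By (3.6), $\sum R_{\mu\nu}t_1^{|\mu|}\tau_1^{|\nu|}\alpha^\mu\beta^\nu=0$ for all $\alpha,\beta$. Each Taylor coefficient of this sum is a polynomial in $(\alpha,\beta)$, so every $R_{\mu\nu}$ vanishes. This is (2). ∎

*Proof of Corollary 2.5.* If $h=\Phi(t,u(t))$ diverges, then $\Phi$ depends on $u$, and we restrict $u$ to a suitable line.

Conversely, given $\Phi$, choose a component $\Phi_j$ and a divergent $u(t)$ with $\partial_u\Phi_j(t,u(t))\neq0$. A high-order perturbation of a suitable polynomial will do. If $\Phi_j(t,u(t))$ converged, then $u$ would converge by Lemma 3.4(b). ∎

*Proof of Theorem 2.6.* Suppose the statement fails for $\ell_0$. For every $N$, choose $h_N$ such that $\rho'(h_N,\bar h_N)|_{\mathcal M}$ has order at least $N$, but no holomorphic solution is congruent to $h_N$ modulo $(t)^{\ell_0}$.

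Let $K$ be the ultrapower of $\mathbb C$ by a nonprincipal ultrafilter, with termwise conjugation. The coefficients of the $h_N$ define a formal map $F$ over $K$. Each coefficient of $\rho'(F,\bar F)|_{\mathcal M}$ is a polynomial in finitely many coefficients of $F$ and $\bar F$. Hence $\rho'(F,\bar F)=0$ on $\mathcal M$.

Take $\delta$ from Lemma 5.2(a), common to the components of $\rho'$. Choose $\ell\ge\ell_0$ greater than the order of $\delta(t,\zeta,F,\bar F)$. Take $X_0\in W_3$ as in (4.5), and set

$$F_1(s,t)=X_0(s,\theta(s,t))\in K[[s]][1/J][[t]]^{n'}.$$

Then $F_1$ is a zero of $\mathcal J(F)$, and $F_1\equiv F \bmod(t)^\ell$. Conjugating coefficients, we see that $\bar F_1(s,\tau)$ is a zero of $\underline{\mathcal J}(\bar F)$. Since $\delta(t,\zeta,F_1,\bar F_1)\ne0$, it follows that

$$\rho'(F_1(s,t),\bar F_1(s,\tau))=0\quad\text{in }K[[s]][1/(J\bar J)][[t,\zeta]].\tag{7.1}$$

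Enlarge the algebra attached to $X_0$ to an algebra $B=\mathbb C[c_1,\dots,c_p]$, with $\bar c_i=c_i$, containing the coefficients of $F$ of degree less than $\ell$. Represent each $c_i$ by a real sequence $c_i(N)$.

The polynomial relations among the $c_i$ form a finitely generated ideal. So, for all $N$ in some set of the ultrafilter, $c_i\mapsto c_i(N)$ defines a homomorphism $\pi:B\to\mathbb C$ which commutes with conjugation and sends $F\bmod(t)^\ell$ to $h_N\bmod(t)^\ell$. The series $X_0^\pi$ converges, by the definition of $W_3$.

Apply $\pi$ to (7.1), and evaluate at a small *real* $s^0$ with $J(s^0)\neq0$. The holomorphic germ $X_0^\pi(s^0,\theta(s^0,t))$ sends $M$ into $M'$ and is congruent to $h_N$ modulo $(t)^\ell$. This is a contradiction. ∎

## §8. Orbits of codimension one

Here $K=\mathbb C$ and $c=1$. We prove sufficiency in Theorem 2.8(1).

*The flat case.* Proposition 4.6(b) and (3.6) give a map $\Phi(t,b(g))$, arbitrarily close to $h$, which sends $M$ into $M'$. Here $g=\bar g$ on $\mathcal M$. Write $b=b_1+ib_2$, where $b_1,b_2$ have real coefficients.

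Complete $g$ to coordinates $(g,\mu)$ on $\mathcal M$, and expand the identity $\rho'=0$ in powers of $\mu$. We obtain convergent equations $R_\alpha(g,b_1(g),b_2(g))=0$. By Noetherianity, finitely many of them suffice. Artin's theorem over $\mathbb R$, applied to their real and imaginary parts, replaces $b_1,b_2$ by close real convergent solutions. ∎

The 1-nonminimal case requires two lemmas in one variable. The first is a standard form of Hensel's lemma.

**Lemma 8.1.** *Let $R(\varepsilon,x,y)$ be a formal system, square in $y$. Suppose that $R(\varepsilon,a,b)=0$ for formal maps $a(\varepsilon),b(\varepsilon)$, and that $\det\partial_yR(\varepsilon,a,b)$ has finite order $e$. For $k>2e$, write $a=a_k+\varepsilon^k\tilde a$, where $a_k$ is the Taylor polynomial of degree $k$. Then there is $Y(\varepsilon,u)$, convergent if $R$ is, such that*

$$R(\varepsilon,a_k+\varepsilon^ku,Y)=0,\qquad Y\equiv b\bmod\varepsilon^{k-e},\qquad Y(\varepsilon,\tilde a)=b.$$

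*Proof.* Substitute $x=a_k+\varepsilon^ku$ and $y=b_k+\varepsilon^{k-e}y'$. Multiply by the adjugate of $\partial_yR(\varepsilon,a_k,b_k)$ and divide by $\varepsilon^k$. The resulting system vanishes at the origin and has invertible $y'$-derivative there. The implicit function theorem, with its uniqueness statement, gives $Y$. ∎

**Lemma 8.2.** *Let $f\in\varepsilon\mathbb C[[\varepsilon]]$. Suppose that $f(\varepsilon\exp\sigma)=\Phi(\sigma,\varepsilon,b(\varepsilon))$, where $\sigma$ is a scalar variable, $\Phi(\sigma,\varepsilon,y)$ is convergent and $b$ is a formal map. Then $f$ converges.*

*Proof.* Choose such a representation in which the number $p$ of components of $b$ is least, and suppose $p\ge1$. Put $\Phi_j=\partial_\sigma^j\Phi|_{\sigma=0}$ and $\vartheta=\varepsilon\,d/d\varepsilon$. Then $\vartheta^jf=\Phi_j(\varepsilon,b)$.

*No nonzero convergent series $R(\varepsilon,y)$ vanishes at $b$.* Otherwise, replacing $R$ by one of its $y$-derivatives, we may also assume that some $\partial_{y_i}R$ is nonzero at $b$. Lemma 8.1 then expresses $b$ convergently through $p-1$ formal series, contrary to the choice of $p$.

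*The gradients $\partial_y\Phi_j(\varepsilon,b)$ have rank $p$.* Otherwise, by the previous step, all $p\times p$ minors of the $\partial_y\Phi_j$ vanish identically. Some nonzero convergent field $\sum c_i(\varepsilon,y)\partial_{y_i}$ then kills $\Phi$. Say $c_1\ne0$, so that $c_1(\varepsilon,b)\ne0$. Let $E(\varepsilon,u,y)$ be its flow at time $u$. Apply Lemma 8.1 to the equation $E_1(\varepsilon,u,b)=x$, with unknown $u$, at the solution $(x,u)=(b_1,0)$. It gives $u(\varepsilon)$ for which $E_1(\varepsilon,u(\varepsilon),b)$ is a polynomial. Replacing $b$ by $E(\varepsilon,u(\varepsilon),b)$ leaves $\Phi(\sigma,\varepsilon,b)$ unchanged and again lowers $p$.

Now choose $\Psi=(\Phi_{j_1},\dots,\Phi_{j_p})$ so that $\det\partial_y\Psi(\varepsilon,b)$ has the least possible order $e$. Put $\Psi^+=(\Phi_{j_1+1},\dots,\Phi_{j_p+1})$ and $a=\Psi(\varepsilon,b)$. Then $\vartheta a=\Psi^+(\varepsilon,b)$. By Cramer's rule and the choice of $e$, the matrix $\partial_y\Psi^+\cdot\operatorname{adj}\partial_y\Psi$ is divisible by $\varepsilon^e$ at $y=b$.

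Apply Lemma 8.1 to $\Psi(\varepsilon,y)=x$. Since $Y\equiv b\bmod\varepsilon^{e+1}$, the matrix

$$\partial_u\big[\Psi^+(\varepsilon,Y)\big]=\varepsilon^k\,\partial_y\Psi^+\,(\partial_y\Psi)^{-1}\big|_{y=Y}$$

is divisible by $\varepsilon^k$. Thus $\Psi^+(\varepsilon,Y)=\alpha(\varepsilon)+\varepsilon^kB(\varepsilon,u)$ with $\alpha$ and $B$ convergent. The equation for $\vartheta a$ becomes

$$\vartheta\tilde a=B(\varepsilon,\tilde a)-k\tilde a+\varepsilon^{-k}(\alpha-\vartheta a_k).$$

The last term has no pole, since the other terms have none. This is a Briot–Bouquet system $\varepsilon\tilde a'=B_1(\varepsilon,\tilde a)$ with $B_1$ convergent. Formal power series solutions of such a system converge, by the classical method of majorants (see [6]). So $b=Y(\varepsilon,\tilde a)$ converges, contradicting $p\ge1$. ∎

*The 1-nonminimal case.* By (3.6), it suffices to find convergent specializations arbitrarily close to any formal map. By Proposition 4.6(b) and §3.5, we need only treat maps $F=b(g(t))$.

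Complete $g$ to coordinates $(g,t^*)$ on $\mathbb C^n$. The ideal $\mathcal P(F)$ is stable under $\partial_{t^*}$ as well as $\partial_\zeta$. By Lemma 3.4(a), $\mathcal J(F)$ is generated by series in $(g,x)$. Choose $r$ of them, $\psi=(\psi_1,\dots,\psi_r)$, with $\det\partial_{x'}\psi\neq0$ at $F$, for a suitable splitting $x=(x',x'')$.

Lemma 8.1 gives a zero $(Q(\varepsilon),P(\varepsilon))$ of $\psi$, arbitrarily close to $b$, in which $P$ is polynomial. Lemma 5.1 gives $\delta\mathcal J(F)\subset(\psi)$ with $\delta\ne0$ at $F$, and hence also at maps close to $F$. So $F_1=(Q(g),P(g))$ is a specialization of $F$. It remains to show that $Q$ converges.

Choose $r$ relations $\rho(t,\tau,x,G)$ of $F$ with $\det\partial_{x'}\rho\ne0$ at $(F,G)$. By Proposition 4.6(b), $G$ has a close specialization $G_1=\Psi(\tau,b^*(g^*(\tau)))$, where $g^*$ is an equation of $\bar V$. If $F_1$ and $G_1$ are close enough to $F$ and $G$, then on $\mathcal M$

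$$\rho(t,\tau,F_1,G_1)=0,\qquad D:=\det\partial_{x'}\rho(t,\tau,F_1,G_1)\ne0.\tag{8.3}$$

The unit $g/g^*$ is not constant on $\mathcal O$. Otherwise we could rescale so that $g-g^*\in(g^2)$. For $\kappa=1$ or $\kappa=i$, the function $g_1=\kappa g+\bar\kappa\,\overline{g^*}$ would then be an equation of $V$ with $g_1-\bar g_1\in(g_1^2)$, which is excluded.

Take coordinates $(\mu,\varepsilon)$ on $\mathcal M$ with $\varepsilon=g^*$, and write $g=\varepsilon u(\mu,\varepsilon)$. All terms in (8.3) are series in $\varepsilon$ whose coefficients are holomorphic on a common polydisc in $\mu$. Choose $\mu^0$ in this polydisc such that $\lambda=u(\mu^0,0)\ne0$, $\partial_\mu u(\mu^0,0)\ne0$, and the leading $\varepsilon$-coefficient of $D$ is nonzero at $\mu^0$.

The implicit function theorem gives a convergent $\mu(\sigma,\varepsilon)$, with $\mu(0)=\mu^0$, along which $u=\lambda\exp\sigma$. Substitute it in (8.3). Then $Q(\lambda\varepsilon\exp\sigma)$ solves a square system in $W_2$ with nonzero Jacobian determinant. By Lemma 3.4(b) it lies in $W_2$. By Lemma 8.2, $Q$ converges. ∎

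## §9. Necessity of the conditions on the source

In both examples below, $M'\subset M\times\mathbb C^a$ and $h=(t,f(t))$. A holomorphic map sending $M$ into $M'$ and close to $h$ has a first component which is a local automorphism of $M$. Composing with its inverse gives a holomorphic map of the form $(t,x(t))$. It suffices to exclude these.

**Proposition 9.1.** *If $c=1$ and $(M,0)$ is neither flat nor 1-nonminimal, the approximation property fails.*

*Proof.* Choose $g$ with $g-\bar g\in(g^2)$. Then $T=1/\bar g-1/g$ is holomorphic on $\mathcal M$ and imaginary on $M$.

Euler's divergent series $f(\varepsilon)=\sum_{j\ge1}(j-1)!\,\varepsilon^j$ satisfies $\varepsilon^2f'=f-\varepsilon$. Integrate this equation, coefficient by coefficient in $\bar g$, along $\varepsilon=\bar g/(1-\sigma\bar g)$ for $\sigma$ from $0$ to $T$. This gives

$$e^{-T/2}f(g)-e^{T/2}f(\bar g)=B,\qquad B:=-\int_0^T\frac{e^{T/2-\sigma}\,\bar g}{1-\sigma\bar g}\,d\sigma.$$

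The function $B$ is holomorphic on $\mathcal M$, and the identity shows that it is imaginary on $M$. So $(t,f(g(t)))$ sends $M$ into the submanifold

$$M'=\{(t,x):\ t\in M,\ 2i\operatorname{Im}(e^{-T/2}x)=B\}.$$

Suppose a holomorphic map $(t,x(t))$ does the same. Then $u=x-f(g)$ is nonzero, and $u=e^T\bar u$ on $\mathcal M$. The closed formal meromorphic form

$$\omega=\frac{du}{u}+d\frac1g=\frac{d\bar u}{\bar u}+d\frac1{\bar g}$$

annihilates the generators of both flows, and hence all their brackets.

These brackets span $T\mathcal M$ generically. Otherwise their span would have constant corank one, and Frobenius' theorem would give a real-analytic real first integral on $M$. Its holomorphic extension would make $M$ flat.

So $\omega=0$, and $g^2\partial_gu=u$ in coordinates containing $g$. Comparing orders in $g$ gives a contradiction. ∎

The second example is a variant of Gabrielov's [5].

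**Proposition 9.2.** *Suppose $m\ge1$, and let $g_1,g_2$ be holomorphic germs, vanishing at $0$ and real on $M$, with independent differentials at $0$. Then the approximation property fails.*

*Proof.* Use normal coordinates, so that $\bar\Theta(w,0,\xi)=\xi$. A holomorphic germ $x$ which is real on $M$ then satisfies $x(w,z)=\bar x(0,z)$, and so depends only on $z$. Put

$$f_1=-\sum_{j\ge2}\sum_{i\le j}\frac{j!}{i!}\,g_1^{j-i}g_2^i,\qquad f_2=\sum_{j\ge2}j!\,g_1^j,\qquad\varphi=\sum_{j\ge2}\sum_{i>j}\frac{j!}{i!}\,g_1^jw_1^i.$$

The series $\varphi$ converges, and $f_1+e^{w_1}f_2-\varphi=(g_2-g_1w_1)f_3$ for a formal series $f_3$ with $f_3(0)=0$. Let

$$E(t,x)=x_1+e^{w_1}x_2-\varphi-(g_2-g_1w_1)x_3.$$

Then $(t,f_1,f_2,f_3,0)$ sends $M$ into the submanifold

$$M'=\{t\in M,\ \operatorname{Im}x_1=\operatorname{Im}x_2=0,\ x_4=\bar w_1E(t,x)\}.$$

Suppose a holomorphic map $(t,x(t))$ does the same. Then $x_4(t)=\zeta_1E(t,x(t))$ on $\mathcal M$, so $E(t,x(t))=0$. Moreover $x_1$ and $x_2$ depend only on $z$.

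Restrict $z$ to a surface on which $g_1,g_2$ are coordinates, and set $g_2=g_1w_1$. We get $(x_1-f_1)+e^{w_1}(x_2-f_2)=0$. The coefficient of each power of $g_1$ has the form $p(w_1)+e^{w_1}q(w_1)$ with $p,q$ polynomials, so $p=q=0$. Thus $x_2=f_2$ on the surface. This is impossible, since $f_2$ diverges. ∎

*End of the proof of Theorem 2.8.* Part 1 follows from §8 and Proposition 9.1.

For part 2, Frobenius' theorem provides $c$ independent real-analytic first integrals of the orbits. They are CR, so they extend to holomorphic germs which are real on $M$. If $c\ge2$ and $m\ge1$, Proposition 9.2 applies. If $c=1$, then $M$ is flat. The case $c=0$ is Corollary 2.4, and the case $m=0$ is Artin's theorem over $\mathbb R$. ∎
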